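\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\HS}{\mathrm{HS}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[From random spins to Brownian sheets]{From random spins to Brownian sheets:\\
the Koml\'os--Major--Tusn\'ady rate in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a strong invariance principle for sums of independent spins over rectangles of $\Z^d$. For fair $\pm1$ spins, and for a large class of bounded spins with vanishing third moment, the sums can be coupled with a Brownian sheet so that the error has an exponential moment bounded uniformly over all rectangles. The largest error in a cube of side $n$ is then $O(\log n)$. Thus the Koml\'os--Major--Tusn\'ady rate, which is optimal, holds in every dimension. When the third moment does not vanish, the best error lies between $(\log n)^{d/2}$ and $(\log n)^{d/2+1}$, so that this rate fails for $d\ge3$. Strong approximations of fractional Brownian sheets with arbitrary Hurst indices follow.
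\end{abstract}

\maketitle

\section{Introduction}

In this paper we couple the partial sums of a field of independent spins with a Brownian sheet, and we ask how small the error can be. The question is suggested by the work of Durieu and Wang \cite{DW19}. They construct $\pm1$-valued fields on random partitions as discrete counterparts of fractional Brownian sheets, taking the relation between the simple random walk and Brownian motion as their model. That relation goes far beyond weak convergence. Its strongest form has had no counterpart for sheets, even for the finest partition, where the spins are independent. We first recall the situation in one dimension.

Let $S_k=X_1+\cdots+X_k$, where the $X_i$ are i.i.d.\ and centered, with unit variance and a finite exponential moment. Koml\'os, Major and Tusn\'ady \cite{KMT} constructed a Brownian motion $W$ such that
\begin{equation}\label{eq:KMT}
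\max_{k\le n}|S_k-W_k|=O(\log n)\quad\text{almost surely.}
\end{equation}
This rate cannot be improved unless the $X_i$ are Gaussian \cite{Bar}. The construction couples the sums over dyadic intervals, from the longest to the shortest, and makes an error of order one at each scale. Chatterjee \cite{Cha} gave another proof for the simple random walk, by Stein's method. For moving averages, \eqref{eq:KMT} yields strong approximations of fractional Brownian motions \cite{KS}, which also arise as weak limits of the partition models of \cite{HS,DW16}.

\medskip

Now let $\{X_i\}_{i\in\Z^d}$ be an i.i.d.\ field, and let $S_k=\sum_{i\in[1,k]}X_i$, where $[1,k]=\prod_{a=1}^d\{1,\dots,k_a\}$. These sums scale to the Brownian sheet \cite{Wic}. This is the case $H=(1/2,\dots,1/2)$ of the fractional Brownian sheet $\B^H$, $H\in(0,1)^d$, the centered Gaussian field with
\[
\E\,\B^H_s\B^H_t=\prod_{a=1}^d\tfrac12\big(s_a^{2H_a}+t_a^{2H_a}-|t_a-s_a|^{2H_a}\big),\qquad s,t\in\R_+^d.
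\]
Several models are known to converge weakly to $\B^H$; see for instance \cite{Lav,Wan,DW19}. Rates of approximation are much less understood. Tusn\'ady \cite{Tus} extended the dyadic construction to the bivariate empirical process, with an error of order $(\log n)^2$. In general dimension, Massart \cite{Mas} and Rio \cite{Rio} treated large classes of sets. For sums in a cube of side $n$, the error in \cite{Rio} is $n^{(d-1)/2}$ up to logarithms, and this is sharp for Euclidean balls.

For rectangles one hopes for much more. However, a site lies in about $(\log n)^d$ dyadic rectangles. A construction that makes an error of order one on each of them loses a power of $\log n$ that grows with $d$. For multivariate empirical distribution functions, losses of this type cannot be avoided \cite{PB}. We know of no earlier result giving the rate \eqref{eq:KMT} for a non-Gaussian i.i.d.\ field in any dimension $d\ge2$.

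\medskip

We show that on the lattice the answer is decided by the third moment. Our spins are bounded and satisfy a mild condition, which holds as soon as their law has two atoms or an absolutely continuous part. The results are the following.

\medskip

\noindent(i) In Section~\ref{sec:main} we show that if $\E X_0^3=0$, then \eqref{eq:KMT} holds in every dimension. This covers fair $\pm1$ spins, and the rate is optimal.

\medskip

\noindent(ii) In Section~\ref{sec:skew} we show that if $\E X_0^3\ne0$, then the best error lies between $(\log n)^{d/2}$ and $(\log n)^{d/2+1}$. For $d\ge3$, the rate \eqref{eq:KMT} therefore holds if and only if $\E X_0^3=0$.

\medskip

\noindent(iii) In Section~\ref{sec:fBs} we couple moving averages of spins with $\B^H$ for every $H\in(0,1)^d$. The error is again $O(\log n)$ when $H\in(0,1/2]^d$.

\medskip

In fact Theorem~\ref{thm:main}, our main result, gives more than \eqref{eq:KMT}. It provides a translation-invariant coupling of the spins with a white noise $W$ such that
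\[
\sup_R\ \E\exp\Big(c\,\Big|\sum_{i\in R}X_i-W(R)\Big|\Big)<\infty,
\]
where $R$ ranges over all finite rectangles of $\Z^d$. The error on a rectangle does not grow with its size at all. We have not found this statement in the literature even for $d=1$.

\medskip

The proof has two parts, and neither uses the dyadic construction. We first show that a Gaussian noise living at all scales can be added to the spins at a bounded cost, although the partial sums of this noise are unbounded. The noise is added from fine scales to coarse scales. At each scale, flipping spins at the corners of large rectangles imitates the new noise, and the noise already present hides the flips. This removes the rounding errors. Once the noise is in place, an Ornstein--Uhlenbeck flow takes the field to white noise. If the third moment vanishes, the main term of its drift has Hermite rank three, and is summable over all scales and shapes. A Hardy-type inequality and hypercontractivity then give exponential moments with no logarithmic loss.

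\medskip

We close this section with three remarks.

\begin{Rem}
All comparisons are made at lattice points. Between neighboring lattice points at distance $n$ from the coordinate hyperplanes, the Brownian sheet itself fluctuates by $n^{(d-1)/2}$.
\end{Rem}

\begin{Rem}
We do not treat unbounded spins. Nor do we treat the dependent Karlin and Hammond--Sheffield fields of \cite{DW19}, which are not given as moving averages of independent spins.
\end{Rem}

\begin{Rem}
Several ingredients come from elsewhere. Bounding a transport cost by the score along a heat flow is due to Otto and Villani \cite{OV}; it was combined with Stein's method in \cite{LNP,Bon}. The coupling by time reversal goes back to F\"ollmer \cite{Fol}; see \cite{Leh,EMZ} for its use in transport inequalities and central limit theorems. Our use of hypercontractivity adapts Nelson's bound for Feynman--Kac functionals \cite{Nel}. Extracting a Bernoulli part from a law is a classical device \cite{McD}. The lower bound in (ii) follows Roth's method of orthogonal functions \cite{Rot}.
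\end{Rem}

\section{Spins with vanishing third moment}\label{sec:main}

In this section we construct the coupling. The Gaussian tools that we use are collected in Appendix~\ref{sec:app}.

\subsection{Model and main result}

Let $d\ge1$, and let $\nu$ be a probability measure on $\R$. We assume throughout that
\begin{equation}\label{eq:nu}
\begin{gathered}
\text{$\nu$ has bounded support, mean $0$ and variance $1$, and}\\
\text{$\nu$ and $\nu(\cdot+h)$ are not mutually singular for some $h>0$.}
\end{gathered}
\end{equation}
The second condition holds if $\nu$ has two atoms or a non-zero absolutely continuous part. Put $\kappa_3=\int x^3\,\nu(dx)$.

Let $X=\{X_i\}_{i\in\Z^d}$ be i.i.d.\ with law $\nu$, and let $Z=\{Z_i\}_{i\in\Z^d}$ be i.i.d.\ standard normal. A rectangle is a product of finite intervals of $\Z$. For a rectangle $R$ we write
\[
S(R)=\sum_{i\in R}X_i,\qquad W(R)=\sum_{i\in R}Z_i,
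\]
and $S_k=S([1,k])$, $W_k=W([1,k])$. Thus $\{W_k\}_{k\in\N^d}$ is a Brownian sheet observed at the lattice points. The mixed difference of a field $U$ is
\[
\Delta U_i=\sum_{e\in\{0,1\}^d}(-1)^{e_1+\cdots+e_d}\,U_{i-e}.
\]
The positive constants $c$ and $C$ may change from line to line, and never depend on $n$.

\begin{Thm}\label{thm:main}
Assume \eqref{eq:nu} and $\kappa_3=0$. There is a stationary random field $\{(X_i,Z_i,U_i)\}_{i\in\Z^d}$, with $X$ and $Z$ distributed as above, such that
\begin{equation}\label{eq:cobound}
X-Z=\Delta U\qquad\text{and}\qquad\E e^{c|U_0|}<\infty.
\end{equation}
In particular, $D_n=\max_{R\subset\{1,\dots,n\}^d}|S(R)-W(R)|$ satisfies
\begin{equation}\label{eq:tail}
\PP(D_n>C\log n+x)\le Ce^{-cx},\qquad n\ge1,\ x\ge0,
\end{equation}
and $D_n=O(\log n)$ almost surely. Conversely, $\liminf_{n}D_n/\log n>0$ almost surely under every coupling of $X$ and $Z$.
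\end{Thm}

We shall deduce the theorem from a statement in finite volume, which also covers $\kappa_3\ne0$. For a real random variable $\xi$, let
\[
\|\xi\|_*=\sup_{p\ge1}\|\xi\|_p/p.
\]
A bound on this norm is equivalent to a bound on an exponential moment. Fix $n=2^N$ with $N\ge1$, and let $\Lambda=\{1,\dots,n\}^d$.

\begin{Prop}\label{prop:finite}
Assume \eqref{eq:nu}. Put $T_n=1$ if $\kappa_3=0$, and $T_n=(\log n)^{d+1}$ otherwise. The restrictions of $X$ and $Z$ to $\Lambda$ can be coupled so that $S_k-W_k=A_k+A_k'$ for every $k\in\Lambda$, where
\begin{equation}\label{eq:AA}
\|A_k\|_*\le C\qquad\text{and}\qquad\log\E e^{\gamma A_k'}\le C\gamma^2T_n\quad\text{for }|\gamma|\le c.
\end{equation}
\end{Prop}

\subsection{Auxiliary estimates}\label{sec:aux}

Until the end of the proof of Proposition~\ref{prop:finite}, we regard $X$ and $Z$ as vectors in the Euclidean space $\R^\Lambda$. For $x\in\R^\Lambda$ and $k\in\Lambda$, we write $x[k]=\ip{x}{\ind_{[1,k]}}$.

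A random vector $E$ is \emph{negligible} if $\max_k\|E[k]\|_*\le C$. We write $Y\approx Y'$ if $Y$ and $Y'$ can be coupled so that $Y-Y'$ is negligible. By gluing couplings, a bounded number of such relations can be chained. The relation is preserved when an independent vector is added to both sides. By Hoeffding's inequality, for a symmetric matrix $T$,
\begin{equation}\label{eq:linear}
\text{$TX$ and $TZ$ are negligible if }\max_k|T\ind_{[1,k]}|\le C.
\end{equation}

We shall use a redundant version of the Haar system. In one dimension, for $0\le j\le N$ and $1\le l\le2^{N-j}$, let
\[
I_{j,l}=\{(l-1)2^j+1,\dots,l2^j\},\qquad\mu_{j,l}=2^{-j}\ind_{I_{j,l}},\qquad\psi_{j,l}=\mu_{j,l}-\mu_{j,l+1},
\]
with the convention $\mu_{j,l}=\psi_{j,l}=0$ for $l>2^{N-j}$. For $j\ge1$,
\begin{equation}\label{eq:refine}
\psi_{j,l}=\tfrac12\psi_{j-1,2l-1}+\psi_{j-1,2l}+\tfrac12\psi_{j-1,2l+1}.
\end{equation}
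In dimension $d$, an \emph{index} is a family $q=(j_a,l_a)_{a\le d}$ of such pairs. Its \emph{shape} is $j=(j_1,\dots,j_d)$, and its \emph{level} is $|q|=|j|=j_1+\cdots+j_d$. It is \emph{odd} if all the $l_a$ are odd. We set
\[
\psi_q=\psi_{j_1,l_1}\otimes\cdots\otimes\psi_{j_d,l_d},\qquad Q_q=I_{j_1,l_1}\times\cdots\times I_{j_d,l_d}.
\]
The following properties are immediate.
\begin{itemize}
\item[(F1)] The support of $\psi_q$ is a rectangle whose $a$-th side has $2^{j_a}$ or $2^{j_a+1}$ points. On it, $\psi_q=\pm2^{-|q|}$. Hence $2^{-|q|}\le|\psi_q|^2\le2^{d-|q|}$.
\item[(F2)] We have $0\le\psi_q[k]\le1$, and $\psi_q[k]=0$ unless $k$ is in the support of $\psi_q$. For a given $k$, this leaves at most $2^d$ indices of each shape.
\item[(F3)] The $\psi_q$ with $q$ odd form an orthogonal basis of $\R^\Lambda$, the Haar basis. Those of a given shape have disjoint supports.
\end{itemize}

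Let $\beta>0$; constants may depend on $\beta$, which will be fixed in Section~\ref{sec:OU}. With independent standard normal variables $g_q$, independent of $X$, define the noise
\[
\cN=\sum_q\sqrt{v_q}\,g_q\psi_q,\qquad v_q=\beta\,2^{|q|/8}.
\]
Its covariance matrix, and the contribution of the odd indices to it, are
\[
\Sigma=\sum_qv_q\,\psi_q\psi_q^\top,\qquad L=\sum_{q\text{ odd}}v_q\,\psi_q\psi_q^\top.
\]
By (F1) and (F2),
\begin{equation}\label{eq:Sigma}
|\Sigma\ind_{[1,k]}|+|L\ind_{[1,k]}|\le C\sum_j2^{|j|/8-|j|/2}\le C.
\end{equation}

Both parts of the proof rest on the following identity.

\begin{Lem}\label{lem:bayes}
Let $G$ be a standard Gaussian vector, $\xi$ a bounded random variable and $Y^0$ a random vector, all three independent. Given a matrix $\Gamma$ and a vector $u\ne0$, put
\[
Y=Y^0+\Gamma(G+\xi u),\qquad y=\ip uG,\qquad J=|u|^2,\qquad z=y+J\xi.
\]
The conditional law of $\xi$ given $(Y,z)$ is proportional to $e^{zx-Jx^2/2}\,\PP(\xi\in dx)$. If $M(z)$ denotes its mean, then for every function $\theta$ of polynomial growth,
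\begin{equation}\label{eq:bayes}
\E\big[(\xi-M(z))\,\theta(z)\mid Y\big]=0.
\end{equation}
\end{Lem}

\begin{proof}
Let $G'=G+\xi u$. Both $Y$ and $z=\ip u{G'}$ are functions of $(Y^0,G')$. By Bayes' formula, the law of $\xi$ given $(Y^0,G')$ is proportional to $e^{-|G'-xu|^2/2}\,\PP(\xi\in dx)$.
\end{proof}

We use \eqref{eq:bayes} in two ways. In the first, $\xi$ is a fair sign.

\begin{Lem}\label{lem:sign}
In the setting of Lemma~\ref{lem:bayes}, let $\xi$ be uniform on $\{-1,1\}$. If $J$ is small enough, there are functions $f$ and $\chi$, depending only on $J$ and $d$, such that
\[
\E[y\mid Y]=\E[f(y)+\xi\chi(y)\mid Y],
\]
$\E f(y)=\E f'(y)=0$, and for all $x\in\R$,
\[
|f(x)|+|\chi(x)|\le C(1+|x|),\qquad|f''(x)|\le CJ^{2d+2}.
\]
\end{Lem}

\begin{proof}
Write $\|h\|_{(r)}=\max_{1\le l\le r}\sup|h^{(l)}|$, and assume $J\le1$. Let $h$ be a smooth odd function with all these seminorms finite. The function $\theta=h\coth$ is smooth and even, and
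\[
|\theta(x)|\le C\|h\|_{(1)}(1+|x|),\qquad\|\theta\|_{(r)}\le C_r\|h\|_{(r+1)}.
\]
For $|x|\le1$ this follows from $h(x)/x=\int_0^1h'(sx)\,ds$. For $|x|\ge1$ it follows from the exponential decay of $\coth-\operatorname{sgn}$ and of its derivatives.

Here $M=\tanh$, so \eqref{eq:bayes} gives
\[
\E[h(y)\mid Y]=\E[h(y)-h(z)+\xi\theta(z)\mid Y].
\]
Splitting into even and odd parts in $\xi$, we write $h(y)-h(z)+\xi\theta(z)=\mathcal Rh(y)+\xi\chi_h(y)$, where $|\chi_h(x)|\le C\|h\|_{(1)}(1+|x|)$ and
\[
\mathcal Rh(x)=h(x)-\frac{h(x+J)+h(x-J)}2+\frac{\theta(x+J)-\theta(x-J)}2.
\]
The function $\mathcal Rh$ is odd, and $\|\mathcal Rh\|_{(r)}\le C_rJ\|h\|_{(r+2)}$.

Starting from $h(x)=x$ and iterating $2d+2$ times, we obtain
\[
\E[y\mid Y]=\E[\tilde h(y)+\xi\tilde\chi(y)\mid Y],
\]
with $\tilde h$ odd, $\|\tilde h\|_{(2)}\le CJ^{2d+2}$ and $|\tilde\chi(x)|\le C(1+|x|)$. For small $J$, the number $\kappa=\E\tilde h'(y)$ satisfies $|\kappa|\le1/2$. Take $f(x)=(\tilde h(x)-\kappa x)/(1-\kappa)$ and $\chi=\tilde\chi/(1-\kappa)$.
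\end{proof}

In the second, $\xi$ has law $\nu$. This is the only place where the third moment enters the construction.

\begin{Lem}\label{lem:rank}
In the setting of Lemma~\ref{lem:bayes}, let $\xi$ have law $\nu$. If $J$ is small enough, there are functions $f$ and $\zeta$, depending only on $J$ and $\nu$, such that
\[
\E[\xi-y\mid Y]=\E[f(y)+\zeta(y,\xi)\mid Y]
\]
and
\[
\E[\zeta(y,\xi)\mid y]=0,\quad|\zeta|\le CJ,\quad|f''|+|f'''|\le C,\quad\E f(y)=\E f'(y)=0.
\]
If $\kappa_3=0$, they can be chosen so that in addition $\E f''(y)=0$.
\end{Lem}

\begin{proof}
Let $V=\mathrm{Var}(\xi\mid z)$ and $K=\mathrm{Cov}(\xi^2,\xi\mid z)$. As $\nu$ has bounded support, $M$, $V$ and $K$ are smooth functions of $(z,J)$, bounded together with each of their partial derivatives.

Let $\theta=a_0+a_1\tanh$, where $a_0=1+O(J)$ and $a_1=O(J)$ will be chosen below, and let $D=(\xi-M(z))\theta(z)$. Define $f(y)=\E[\xi-y-D\mid y]$ and $\zeta=\xi-y-D-f(y)$. The identity in the statement follows from \eqref{eq:bayes}. The bounds on $\zeta$, $f''$ and $f'''$ follow from
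\[
\xi-y-D=-y+(M\theta)(y+J\xi)+\xi\,\big(1-\theta(y+J\xi)\big).
\]
Since $\E[D\mid z]=0$, we have $\E f(y)=0$. Gaussian integration by parts and the substitution $y=z-J\xi$ give
\begin{align*}
J\,\E f'(y)&=-J-\E[yD]=J\,\big(\E[V\theta]-1\big),\\
J^2\,\E f''(y)&=-\E[y^2D]=J\,\E[(2zV-JK)\theta].
\end{align*}
We have $\E z=0$, $\E|z|^l\le C_lJ^{l/2}$ and $V=1+\kappa_3z+O(z^2+J)$. Hence
\[
\E V=1+O(J),\qquad\E[V\tanh z]=O(J).
\]
In general, it suffices to take $a_0=1/\E V$ and $a_1=0$.

Suppose that $\kappa_3=0$. Then $\E z^3=0$, and for some real $c_1,c_2,c_3$,
\[
V=1+c_1z^2+c_2J+O(|z|^3+J|z|+J^2),\qquad K=c_3z+O(z^2+J).
\]
It follows that
\[
\E[2zV-JK]=O(J^2),\qquad\E[(2zV-JK)\tanh z]=2J+O(J^2).
\]
The conditions $\E f'(y)=\E f''(y)=0$ thus form a linear system
\[
(1+O(J))\,a_0+O(J)\,a_1=1,\qquad O(J)\,a_0+(2+O(J))\,a_1=0.
\]
Its solution satisfies $a_0=1+O(J)$ and $a_1=O(J)$.
\end{proof}

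\subsection{Adding the noise}

The vector $\cN$ is far from negligible, since the variance of $\cN[k]$ can be of order $n^{d/8}$. Nevertheless, the spins absorb it.

\begin{Prop}\label{prop:noise}
For every $\beta>0$, we have $X\approx X+\cN$.
\end{Prop}

\begin{proof}
Only the second condition in \eqref{eq:nu} is used. Multiplying $X$ by a constant amounts to changing $\beta$, so we may assume that $h=2$. The measure $\rho=\nu(\cdot+1)\wedge\nu(\cdot-1)$ is then non-zero, and $\nu\ge\rho*\frac12(\delta_{-1}+\delta_1)$. We can therefore write
\[
X_i=X_i'+\omega_i\epsilon_i.
\]
Here the pairs $(X_i',\omega_i)$ are i.i.d., $\omega_i\in\{0,1\}$, $\PP(\omega_i=1)>0$, and the $\epsilon_i$ are independent fair signs, independent of these pairs. Let $m_0$ be a large constant.

\medskip

\noindent\emph{Step 1: plaquettes.} Fix a shape $j$ of level $m=|j|>m_0$. For $x\in\Lambda$, define the plaquette
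\[
\varphi_x=\varphi_{j,x}=\bigotimes_{a=1}^d\big(\delta_{x_a}-\delta_{x_a+2^{j_a}}\big),
\]
where $\delta_s$ is the $s$-th basis vector of $\R^n$, and $\delta_s=0$ for $s>n$. If $q$ has shape $j$, the $2^m$ plaquettes $\varphi_x$, $x\in Q_q$, have disjoint supports, and
\begin{equation}\label{eq:average}
\psi_q=2^{-m}\sum_{x\in Q_q}\varphi_x.
\end{equation}

In one dimension, let $l_i(s)$ be the odd integer such that $s$ lies in the support of $\psi_{i,l_i(s)}$. By telescoping, for $s\in I_{j,l}$,
\[
\delta_s-\delta_{s+2^j}=\psi_{j,l}+\frac12\sum_{i<j}\big(\pm\psi_{i,l_i(s)}\pm\psi_{i,l_i(s+2^j)}\big),
\]
where the terms containing $s+2^j$ are omitted if $s+2^j>n$. Take the tensor product of these identities. It contains a single term of shape $j$, to which we apply \eqref{eq:refine} in one coordinate. We obtain
\[
\varphi_x=\sum_rc_{x,r}\,\psi_r,
\]
where $r$ ranges over the indices of shape $j'\le j$ (coordinatewise), $j'\ne j$. By construction:
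\begin{itemize}
\item[(a)] $|c_{x,r}|\le C$, and for each $x$ there are at most $C$ indices $r$ of each shape with $c_{x,r}\ne0$;
\item[(b)] for each $r$, there are at most $C2^{|r|}$ sites $x\in\Lambda$ with $c_{x,r}\ne0$.
\end{itemize}
Let $\ell=8\log_2m$. The local part of the plaquette is $\varphi_{j,x}^{\rm loc}=\sum_{|r|\le\ell}c_{x,r}\psi_r$.

\medskip

\noindent\emph{Step 2: an auxiliary noise.} Let $\alpha_{j,x}$ be Bernoulli variables with mean $2^{-|j|/4}$, and let $g_{j,x}$ be standard normal. All are independent of each other and of the previous variables. Put
\[
\cN'=\sum_{|j|>m_0}\ \sum_{x\in\Lambda}\alpha_{j,x}\,|j|^{1/4}g_{j,x}\,\varphi_{j,x}^{\rm loc}.
\]
Fix $k$ and a shape $j$ of level $m$. By (a) and (F2), $|\varphi_{j,x}^{\rm loc}[k]|\le C(\log m)^d$. By (b) and (F2), this quantity vanishes for all but $C\ell^d2^\ell\le Cm^9$ sites $x$. There are at most $(m+1)^{d-1}$ shapes of level $m$. Therefore
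\[
\log\E e^{\pm\cN'[k]}\le C\sum_{m>m_0}m^{d+8}\,2^{-m/4}\exp\big(Cm^{1/2}(\log m)^{2d}\big)\le C,
\]
and $\cN'$ is negligible. So is the part of $\cN$ with $|q|\le m_0$. We add these two vectors to $X$. We then add the remaining terms of $\cN$ one at a time, in order of increasing level.

We claim that the vectors before and after the addition of $\sqrt{v_q}\,g_q\psi_q$ can be coupled so that their difference is $\vartheta_q\psi_q$, with
\begin{equation}\label{eq:claim}
\|\vartheta_q\|_*\le C|q|^{-d-1}.
\end{equation}
Given the claim, we glue these couplings. By (F2),
\[
\Big\|\sum_q\vartheta_q\psi_q[k]\Big\|_*\le C\sum_{m>m_0}m^{d-1}m^{-d-1}\le C.
\]
Hence $X\approx X+\cN'+\cN\approx X+\cN$, as desired.

\medskip

\noindent\emph{Step 3: a formula for the score.} Fix $q$, with shape $j$ and level $m>m_0$. For $s\in[0,v_q]$, let
\[
Y=X+\cN'+\sum_{r\text{ before }q}\sqrt{v_r}\,g_r\psi_r+\sqrt s\,g_q\psi_q.
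\]
The sum contains all indices of level less than $m$. By \eqref{eq:refine}, its covariance dominates a positive multiple of $\psi_q\psi_q^\top$. By Lemma~\ref{lem:heat}, the claim follows if we find a random variable $\Xi$ such that
\begin{equation}\label{eq:score}
\E\,\partial_{\psi_q}F(Y)=\E[\Xi F(Y)],\qquad\|\Xi\|_*\le Cm^{-d-1}2^{-m/8},
\end{equation}
for all smooth compactly supported $F$.

From now on, $x$ and $x'$ range over $Q_q$. Define the Gaussian variables
\[
\tilde y_x=\sum_rc_{x,r}v_r^{-1/2}g_r,\qquad y_x=m^{-1/4}g_{j,x}+\sum_{|r|>\ell}c_{x,r}v_r^{-1/2}g_r,
\]
and put $J_{xx'}=\E y_xy_{x'}$. By (a),
\begin{equation}\label{eq:Jsmall}
\E\tilde y_x^2\le C,\qquad J_{xx}\le m^{-1/2}+C2^{-\ell/16}\le Cm^{-1/2}.
\end{equation}

Let $\iota_x$ be the indicator of the event that $\alpha_{j,x}=1$ and that, on the support of $\varphi_x$, we have $\omega=1$ and $\epsilon=\sigma_x\varphi_x$ for some sign $\sigma_x$. Set $\sigma_x=0$ if $\iota_x=0$. The pairs $(\iota_x,\sigma_x)$ are i.i.d.\ and independent of the Gaussian variables, and $\bar\iota=\E\iota_x\ge c2^{-m/4}$.

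Condition on the non-Gaussian variables and integrate by parts. In an expectation, $\partial_{\varphi_x}F(Y)$ can then always be replaced by $\tilde y_xF(Y)$. When $\alpha_{j,x}=1$, it can also be replaced by $y_xF(Y)$. By \eqref{eq:average},
\[
\E\,\partial_{\psi_q}F(Y)=2^{-m}\sum_x\E\Big[\Big(\Big(1-\frac{\iota_x}{\bar\iota}\Big)\tilde y_x+\frac{\iota_x}{\bar\iota}\,y_x\Big)F(Y)\Big].
\]

Next condition on $\iota_x=1$ and on all the non-Gaussian information except $\sigma_x$. Then $\sigma_x$ is a fair sign, which enters $Y$ through the term $\sigma_x\varphi_x$. Write the Gaussian part of $Y$ as $\Gamma G$, where $G$ lists the variables $g_r$ and $g_{j',x'}$, and write $y_x=\ip uG$. Then $\Gamma u=\varphi_x$, so we are in the setting of Lemma~\ref{lem:bayes}. By \eqref{eq:Jsmall}, Lemma~\ref{lem:sign} applies if $m_0$ is large. It gives deterministic functions $f_x$ and $\chi_x$ with
\[
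\E[\iota_xy_xF(Y)]=\E\big[\iota_x\big(f_x(y_x)+\sigma_x\chi_x(y_x)\big)F(Y)\big],\qquad|f_x''|\le Cm^{-d-1}.
\]
The identity in \eqref{eq:score} therefore holds with $\Xi=\Xi_1+\Xi_2$, where
\begin{align*}
\Xi_1&=2^{-m}\sum_xf_x(y_x),\\
\Xi_2&=2^{-m}\sum_x\Big[\Big(1-\frac{\iota_x}{\bar\iota}\Big)\big(\tilde y_x-f_x(y_x)\big)+\frac{\sigma_x}{\bar\iota}\,\chi_x(y_x)\Big].
\end{align*}

\medskip

\noindent\emph{Step 4: the size of the score.} Given the Gaussian variables, the brackets in $\Xi_2$ are independent, centered and bounded by $C2^{m/4}(1+|y_x|+|\tilde y_x|)$. By the inequalities of Hoeffding and Minkowski, $\|\Xi_2\|_p\le Cp\,2^{-m/4}$ for $p\ge2$.

As a function of $G$, the variable $\Xi_1$ satisfies $\E\Xi_1=0$ and $\E\nabla\Xi_1=0$. Moreover,
\[
\|\nabla^2\Xi_1\|_{\HS}^2=2^{-2m}\sum_{x,x'}f_x''(y_x)f_{x'}''(y_{x'})J_{xx'}^2\le Cm^{-2d-2}\,2^{-2m}\sum_{x,x'}J_{xx'}^2.
\]
By (a), the indices of shape $j'$ contribute at most $C2^{-|j'|/8}$ to $|J_{xx'}|$. By (a) and (b), their contribution vanishes except for a proportion $C2^{|j'|-m}$ of the pairs $(x,x')$. Hence
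\[
\Big(2^{-2m}\sum_{x,x'}J_{xx'}^2\Big)^{1/2}\le2^{-m/2}+C\sum_{j'\le j}2^{-|j'|/8}\,2^{(|j'|-m)/2}\le C2^{-m/8}.
\]
Two applications of \eqref{eq:poincare} give $\|\Xi_1\|_p\le Cp\,m^{-d-1}2^{-m/8}$. This proves \eqref{eq:score}, and with it \eqref{eq:claim}.
\end{proof}

\subsection{An Ornstein--Uhlenbeck flow}\label{sec:OU}

By (F1) and (F3), the matrix $L$ is diagonal in the Haar basis, with eigenvalues
\[
\lambda_q=v_q|\psi_q|^2\ge\beta\,2^{-7|q|/8}.
\]
Let $B$ be a Brownian motion in $\R^\Lambda$ independent of $X$, and let
\[
dY_t=-LY_t\,dt+\sqrt{2L}\,dB_t,\qquad Y_0=X.
\]
Then
\[
Y_t=e^{-tL}X+(1-e^{-2tL})^{1/2}G_t,
\]
where each $G_t$ is a standard Gaussian vector, and the process $\{G_t\}_{t>0}$ is independent of $X$. Put
\[
J_t=(e^{2tL}-1)^{-1},\qquad y_t=J_t^{1/2}G_t,\qquad\varpi(i)=\prod_{a=1}^d(1+|i_a|).
\]
If $i$ and $i'$ lie in the support of some $\psi_q$ of shape $j$, then $2^{j_a+1}\ge1+|i_a-i_a'|$ for all $a$. The eigenvalues of $J_t$ are at most $1/(2t\lambda_q)$. Summing over these shapes, we get
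\begin{equation}\label{eq:J}
|J_t(i,i')|\le\frac{C_d}{\beta t}\,\varpi(i-i')^{-1/8},
\end{equation}
where $C_d$ depends only on $d$. We now fix $\beta\ge1$ so large that Lemma~\ref{lem:rank} applies with $J=J_t(i,i)$, for all $i$ and all $t\ge1/2$.

\begin{Prop}\label{prop:OU}
The vector $Y_{1/2}$ can be coupled with $Z$ so that $(Y_{1/2}-Z)[k]=A_k+A_k'$ for every $k\in\Lambda$, where $A_k$ and $A_k'$ satisfy \eqref{eq:AA}.
\end{Prop}

\begin{proof}
\emph{Step 1: the coupling.} Let $p_t$ be the density of $Y_t$. Since $\nabla\log p_t(Y_t)=-\E[(1-e^{-2tL})^{-1/2}G_t\mid Y_t]$, we have
\[
Y_t+\nabla\log p_t(Y_t)=e^{-tL}\,\E[X-y_t\mid Y_t].
\]
By Lemma~\ref{lem:reverse}, there is a standard Gaussian vector $Z$ such that, for every $k$,
\begin{equation}\label{eq:displacement}
(Y_{1/2}-Z)[k]=\int_{1/2}^\infty\E\big[\ip{b_t}{X-y_t}\mid Y_t\big]\,dt,
\end{equation}
where
\[
b_t=2Le^{-(2t-1/2)L}\ind_{[1,k]}=2\sum_{q\text{ odd}}v_q\,e^{-(2t-1/2)\lambda_q}\,\psi_q[k]\,\psi_q.
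\]
Fix $k$. We use (F1)--(F3), together with $2t-1/2\ge t$, $\lambda_q\ge n^{-d}$ and $e^{-x}\le x^{-1/2}$. This gives
\begin{gather}
|b_t(i)|\le Ce^{-t/n^d}\,\varpi(i-k)^{-7/8},\label{eq:b1}\\
|b_t|^2\le C\sum_j2^{-3|j|/4}\big(t\,2^{-7|j|/8}\big)^{-1/2}\le Ct^{-1/2}.\label{eq:b2}
\end{gather}

For each site $i$, apply Lemma~\ref{lem:rank} to $Y_t$, with $\xi=X_i$, $\Gamma=(1-e^{-2tL})^{1/2}$, and $u$ the $i$-th column of $J_t^{1/2}$. Call the resulting functions $f_{t,i}$ and $\zeta_{t,i}$. Define
\[
\Phi_t=t\sum_ib_t(i)\,f_{t,i}(y_t(i)),\qquad\bar\Phi_t=\E[\Phi_t\mid Y_t].
\]
Then \eqref{eq:displacement} equals $A_k+A_k'$, with
\[
A_k=\int_{1/2}^\infty\E\Big[\sum_ib_t(i)\,\zeta_{t,i}(y_t(i),X_i)\,\Big|\,Y_t\Big]dt,\qquad A_k'=\int_{1/2}^\infty\bar\Phi_t\,\frac{dt}t.
\]
Given $y_t$, the variables $\zeta_{t,i}(y_t(i),X_i)$ are independent, centered and bounded by $C/t$. By Hoeffding's inequality and \eqref{eq:b2},
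\[
\|A_k\|_*\le C\int_{1/2}^\infty t^{-5/4}\,dt\le C.
\]

\medskip

\noindent\emph{Step 2: a fixed time.} Regard $\Phi_t$ as a function of $G_t$. We shall use the elementary inequality
\begin{equation}\label{eq:conv}
\sum_{i'\in\Z^d}\varpi(i-i')^{-s}\,\varpi(i')^{-s'}\le C\varpi(i)^{1-s-s'},\qquad s,s'\in(0,1),\ s+s'>1,
\end{equation}
which is a product of $d$ one-dimensional inequalities.

Let $D$ be the diagonal matrix with entries $\varpi(i-k)^{-7/8}$. By \eqref{eq:b1}, the Hessian of $\Phi_t$ lies between $\pm Ct\,J_t^{1/2}DJ_t^{1/2}$. Its operator norm is therefore at most $Ct\,\|D^{1/2}J_tD^{1/2}\|$. By \eqref{eq:J} and \eqref{eq:conv},
\[
t\sum_{i'}\varpi(i-k)^{-7/16}\,|J_t(i,i')|\,\varpi(i'-k)^{-7/16}\,\varpi(i'-k)^{-1/2}\le C\varpi(i-k)^{-1/2}.
\]
Schur's test now yields the Hardy-type bound
\begin{equation}\label{eq:hess}
\|\nabla^2\Phi_t\|_{\rm op}\le C.
\end{equation}

For $l=2,3$, the bounds \eqref{eq:J} and \eqref{eq:b1} give
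\begin{align*}
\|\nabla^l\Phi_t\|_{\HS}^2&\le Ct^2\sum_{i,i'}|b_t(i)|\,|b_t(i')|\,|J_t(i,i')|^l\\
&\le Ct^{2-l}e^{-t/n^d}\sum_{i\in\Lambda}\varpi(i-k)^{-(6+l)/8},
\end{align*}
where we used \eqref{eq:conv} with $s=l/8$ and $s'=7/8$. The last sum is at most $C(\log n)^d$ for $l=2$, and at most $C$ for $l=3$.

By Lemma~\ref{lem:rank}, $\E\Phi_t=0$ and $\E\nabla\Phi_t=0$. If $\kappa_3=0$, then also $\E\nabla^2\Phi_t=0$. Applying \eqref{eq:poincare} with $p=2$ once or twice, we obtain
\[
\E|\nabla\Phi_t|^2\le C\eta_t,\qquad
\eta_t=\begin{cases}1/t&\text{if }\kappa_3=0,\\ e^{-t/n^d}(\log n)^d&\text{otherwise.}\end{cases}
\]
By \eqref{eq:hess} and Lemma~\ref{lem:second},
\begin{equation}\label{eq:mgf}
\log\E e^{\gamma\Phi_t}\le C\gamma^2\eta_t\qquad\text{for }|\gamma|\le c.
\end{equation}

\medskip

\noindent\emph{Step 3: summing over times.} Fix $t\in[1/2,2]$, and let $t_l=4^lt$ for $l\ge0$. In the Haar basis, the coordinates of $\{G_s\}_{s>0}$ are independent processes. The correlation of the $q$-th one between times $t_l$ and $t_{l+1}$ is
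\[
\Big(\frac{e^{2t_l\lambda_q}-1}{e^{8t_l\lambda_q}-1}\Big)^{1/2}\le\frac12.
\]
Fix an integer $l_0$. For $l\le l_0+1$, let
\[
w_l=\E\Big[\exp\Big(\gamma\sum_{l'=l}^{l_0}\bar\Phi_{t_{l'}}\Big)\,\Big|\,Y_{t_l}\Big],
\]
so that $w_{l_0+1}=1$. By the Markov property, for $l\le l_0$,
\[
w_l=e^{\gamma\bar\Phi_{t_l}}P_l,\qquad P_l=\E[w_{l+1}\mid Y_{t_l}]=\E[w_{l+1}\mid X,G_{t_l}].
\]
Given $X$, the variable $w_{l+1}$ is a function of $G_{t_{l+1}}$. Hypercontractivity \eqref{eq:nelson} thus gives $\E[P_l^4\mid X]^{1/2}\le\E[w_{l+1}^2\mid X]$.

Since $P_l$ is a function of $Y_{t_l}$, we may apply Jensen's inequality given $Y_{t_l}$. We then apply the Cauchy--Schwarz inequality given $X$, and recall that $\Phi_{t_l}$ is independent of $X$:
\[
\E w_l^2\le\E\big[e^{2\gamma\Phi_{t_l}}P_l^2\big]\le\big(\E e^{4\gamma\Phi_{t_l}}\big)^{1/2}\,\E w_{l+1}^2.
\]
Iterate this bound, use \eqref{eq:mgf}, and let $l_0\to\infty$. By Fatou's lemma, for $|\gamma|\le c$,
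\[
\log\E\exp\Big(\gamma\sum_{l\ge0}\bar\Phi_{4^lt}\Big)\le C\gamma^2\sum_{l\ge0}\eta_{4^lt}\le C\gamma^2T_n.
\]
Finally $A_k'=\int_{1/2}^2\sum_{l\ge0}\bar\Phi_{4^lt}\,dt/t$, and Jensen's inequality in $t$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
As quadratic forms, $\Sigma\ge L\ge1-e^{-L}$. Hence $\Sigma'=\Sigma-(1-e^{-L})$ is a covariance matrix. Let $\cN''$ be an independent centered Gaussian vector with covariance $\Sigma'$.

By \eqref{eq:linear} and \eqref{eq:Sigma}, the vector $(1-e^{-L/2})X$ is negligible. With Proposition~\ref{prop:noise}, this gives
\[
X\approx X+\cN\approx e^{-L/2}X+\cN\stackrel d=Y_{1/2}+\cN''.
\]
Proposition~\ref{prop:OU} couples the last vector with $Z+\cN''$, which has the law of $(1+\Sigma')^{1/2}Z$. By the spectral theorem and \eqref{eq:Sigma},
\[
\big|\big((1+\Sigma')^{1/2}-1\big)\ind_{[1,k]}\big|\le|\Sigma'\ind_{[1,k]}|\le|\Sigma\ind_{[1,k]}|+|L\ind_{[1,k]}|\le C.
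\]
So $Z+\cN''\approx Z$, by \eqref{eq:linear}. It remains to glue the couplings and to include the negligible terms in $A_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the coupling of Proposition~\ref{prop:finite}, and put $U_k=S_k-W_k$ for $k\in\Lambda$. Since $T_n=1$, we have $\E e^{c|U_k|}\le C$. Also, $X_i-Z_i=\Delta U_i$ for $i\in\{2,\dots,n\}^d$.

Extend the three fields by zero outside $\Lambda$, and move the origin to an independent uniform point of $\Lambda$. The resulting laws on $(\R^3)^{\Z^d}$ are tight as $n\to\infty$. A fixed finite set of sites falls inside the translate of $\{2,\dots,n\}^d$ with probability tending to one. Hence every subsequential limit is stationary, has the required marginals for $X$ and $Z$, and satisfies $X-Z=\Delta U$. The exponential moment passes to the limit by Fatou's lemma. This proves \eqref{eq:cobound}.

For $R\subset\{1,\dots,n\}^d$, the difference $S(R)-W(R)$ is a signed sum of $2^d$ values of $U$ in $\{0,\dots,n\}^d$. A union bound gives \eqref{eq:tail}, and the Borel--Cantelli lemma gives the almost sure bound.

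For the converse, let $|X_i|\le K$ and $\ell=\lfloor(\log n)/(2(K+1)^2)\rfloor$. The cube contains $\lfloor n/\ell\rfloor$ disjoint segments $R$ of $\ell$ sites. For large $n$, each satisfies $W(R)\ge(K+1)\ell$ with probability at least $n^{-1/2}$, independently of the others. By the Borel--Cantelli lemma, almost surely one of them does so for all large $n$. Then $D_n\ge\ell$.
\end{proof}

\section{Spins with non-vanishing third moment}\label{sec:skew}

In this section we show that the assumption $\kappa_3=0$ cannot be removed from Theorem~\ref{thm:main}. The simplest example is a biased coin, centered and normalized.

\subsection{Main result}

\begin{Thm}\label{thm:skew}
Assume \eqref{eq:nu} and $\kappa_3\ne0$.

\noindent{\rm(i)} Under every coupling of $X$ and $Z$, with probability tending to one, and almost surely for all large $n$,
\[
\frac1{n^d}\sum_{k\in\{1,\dots,n\}^d}(S_k-W_k)^2\ge c(\log n)^d.
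\]
In particular, $D_n\ge c(\log n)^{d/2}$.

\noindent{\rm(ii)} For every $n\ge2$, there is a coupling such that $\PP\big(D_n>C(\log n)^{d/2+1}\big)\le1/n$.
\end{Thm}

Thus, under \eqref{eq:nu}, a coupling with $\sup_k\E(S_k-W_k)^2<\infty$ exists if and only if $\kappa_3=0$. For $d\ge3$, the same condition is necessary and sufficient for a coupling with $D_n=O(\log n)$.

\subsection{Proof of Theorem~\ref{thm:skew}}

By comparison with the neighboring powers of two, we may assume that $n=2^N$ is large. We keep the notation of Section~\ref{sec:aux}.

\begin{proof}[Proof of the lower bound]
Let $E_k=S_k-W_k$. Fix a shape $j$ with $1\le j_a\le N/4$ for all $a$, and let $m=|j|$. There are $M=n^d2^{-m-d}$ odd indices $q$ of this shape. For each of them, put $\tau_q(i)=\sum_{k\ge i}\psi_q(k)$, so that
\[
\ip{\psi_q}E=\ip{\tau_q}{X-Z}.
\]
The function $(-1)^d\tau_q$ is a product of tent functions. It takes values in $[0,1]$, vanishes outside the support of $\psi_q$, and is at least $2^{-d}$ on $2^m$ sites.

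Let $\xi_q=2^{-m/2}\ip{\tau_q}X$ and $\xi_q'=2^{-m/2}\ip{\tau_q}Z$. Each of these two families is i.i.d., with eighth moments bounded by $C$. Moreover,
\[
|\E\xi_q^3|=2^{-3m/2}\,|\kappa_3|\sum_i|\tau_q(i)|^3\ge c2^{-m/2},\qquad\E\xi_q'^3=0.
\]
By Chebyshev's inequality, outside an event of probability $C2^m/M\le Cn^{-d/2}$,
\[
\Big|\frac1M\sum_q(\xi_q^3-\xi_q'^3)\Big|\ge c2^{-m/2},\qquad\frac1M\sum_q(\xi_q^4+\xi_q'^4)\le C.
\]
The Cauchy--Schwarz inequality then gives $\sum_q(\xi_q-\xi_q')^2\ge cM2^{-m}$. Therefore
\[
\sum_q\frac{\ip{\psi_q}E^2}{|\psi_q|^2}=2^{2m-d}\sum_q(\xi_q-\xi_q')^2\ge cn^d.
\]
We sum over the $\lfloor N/4\rfloor^d$ shapes and use (F3). This yields $|E|^2\ge cn^dN^d$, except with probability $CN^d2^{-dN/2}$. The last bound does not depend on the coupling, and is summable in $N$.
\end{proof}

\begin{proof}[Proof of the upper bound]
Use the coupling of Proposition~\ref{prop:finite}, with $\gamma=\pm(\log n)^{-d/2}$ in \eqref{eq:AA}. For a large constant $K$,
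\[
\PP\big(|A_k'|>K(\log n)^{d/2+1}\big)+\PP\big(|A_k|>K\log n\big)\le n^{-d-1}.
\]
A union bound over $k\in\Lambda$ finishes the proof, since $D_n\le2^d\max_k|S_k-W_k|$.
\end{proof}

\section{Fractional Brownian sheets}\label{sec:fBs}

In this section we filter the spins so that their partial sums have the covariance of a fractional Brownian sheet. The stationary form \eqref{eq:cobound} of the coupling then allows a summation by parts, in the spirit of \cite{KS}.

\subsection{Model and main result}

For $h\in(0,1)$, fractional Gaussian noise has covariance $\frac1{2\pi}\int_{-\pi}^\pi\cos(l\theta)f_h(\theta)\,d\theta$ at lag $l$, where
\[
f_h(\theta)=C_h(1-\cos\theta)\sum_{m\in\Z}|\theta+2\pi m|^{-2h-1}
\]
and $C_h>0$; see \cite[Section 7.2]{ST}. Let $\{c^h_l\}_{l\in\Z}$ be the Fourier coefficients of $\sqrt{f_h}$. For $H\in(0,1)^d$, define
\[
X^H_i=\sum_{l\in\Z^d}\Big(\prod_{a=1}^dc^{H_a}_{i_a-l_a}\Big)X_l,\qquad S^H_k=\sum_{i\in[1,k]}X^H_i.
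\]
The field $\{S^H_k\}_{k\in\N^d}$ has the same covariance as $\{\B^H_k\}_{k\in\N^d}$.

\begin{Thm}\label{thm:fBs}
Assume \eqref{eq:nu} and $\kappa_3=0$. For every $H\in(0,1)^d$, there is a coupling of $S^H$ with a fractional Brownian sheet $\B^H$ such that
\[
\|S^H_k-\B^H_k\|_*\le C\prod_{a=1}^dk_a^{(H_a-1/2)_+},\qquad k\in\N^d,
\]
where $C$ may depend on $H$. Consequently, almost surely,
\[
\max_{k\in\{1,\dots,n\}^d}|S^H_k-\B^H_k|=O\big(n^{\sum_a(H_a-1/2)_+}\log n\big).
\]
\end{Thm}

\subsection{Proof of Theorem~\ref{thm:fBs}}

We first show that
\begin{equation}\label{eq:variation}
\sum_{l\in\Z}|c^h_{k+l}-c^h_l|\le Ck^{(h-1/2)_+},\qquad k\in\N.
\end{equation}
This is trivial for $h=1/2$, since $f_{1/2}=1$. In general, $\sqrt{f_h}$ is smooth outside $2\pi\Z$, and its $r$-th derivative is $O(|\theta|^{1/2-h-r})$ near zero. Cut the Fourier integral smoothly at $|\theta|=1/(1+|l|)$, and integrate the outer part by parts three times. Doing the same for $(e^{\mathrm i\theta}-1)\sqrt{f_h}$, we get
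\[
|c^h_l|\le C(1+|l|)^{h-3/2},\qquad|c^h_{l+1}-c^h_l|\le C(1+|l|)^{h-5/2}.
\]
For $h\ne1/2$, \eqref{eq:variation} follows by using the first bound for $|l|\le2k$ and the second for $|l|>2k$.

Take $(X,Z,U)$ from Theorem~\ref{thm:main}, and define $\B^H_k$ in the same way as $S^H_k$, with $Z$ in place of $X$. This Gaussian field has the right covariance, so it extends to a fractional Brownian sheet on a larger probability space. With $\phi_a(l)=\sum_{i=1}^{k_a}c^{H_a}_{i-l}$,
\[
S^H_k-\B^H_k=\sum_{l\in\Z^d}\Big(\prod_a\phi_a(l_a)\Big)\Delta U_l=\sum_{l\in\Z^d}\Big(\prod_a\big(c^{H_a}_{k_a-l_a}-c^{H_a}_{-l_a}\big)\Big)U_l.
\]
To justify the summation by parts, truncate each $\phi_a$ to a large interval. The truncations converge in $\ell^2$, and their increments converge in $\ell^1$. Both sides therefore converge in $L^2$.

The first assertion now follows from \eqref{eq:variation} and $\|U_0\|_*<\infty$. The second follows by a union bound and the Borel--Cantelli lemma. \qed

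\appendix

\section{Gaussian tools}\label{sec:app}

Let $G$ and $G'$ be independent standard Gaussian vectors. Let $f$ be a smooth map between Euclidean spaces, whose derivative $\nabla f$ has polynomial growth. Pisier's inequality \cite{Pis} states that for every convex function $\Psi$,
\[
\E\Psi\big(f(G)-\E f(G)\big)\le\E\Psi\big(\tfrac\pi2\nabla f(G)G'\big).
\]
Writing $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, we deduce that
\begin{equation}\label{eq:poincare}
\big\|\,|f(G)-\E f(G)|\,\big\|_p\le C\sqrt p\,\big\|\,\|\nabla f(G)\|_{\HS}\big\|_p,\qquad p\ge2,
\end{equation}
with an absolute constant $C$. For real-valued $f$, we also get
\begin{equation}\label{eq:exp}
\E e^{f(G)-\E f(G)}\le\E e^{2|\nabla f(G)|^2}.
\end{equation}

Next, let $G''$ have coordinates $\varrho_iG_i+(1-\varrho_i^2)^{1/2}G_i'$, with $0\le\varrho_i\le1/2$. Nelson's hypercontractivity theorem \cite{Nel} implies that for every square-integrable $w$,
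\begin{equation}\label{eq:nelson}
\big\|\E[w(G'')\mid G]\big\|_4\le\|w(G'')\|_2.
\end{equation}

The three lemmas below are known. The first is a second-order concentration inequality of the type studied in \cite{BCG}.

\begin{Lem}\label{lem:second}
If $\Phi$ is smooth, $\E\Phi(G)=0$ and $\|\nabla^2\Phi\|_{\rm op}\le1/6$ everywhere, then $\log\E e^{\Phi(G)}\le4\,\E|\nabla\Phi(G)|^2$.
\end{Lem}

\begin{proof}
Let $\Psi=2|\nabla\Phi|^2$. As $|\nabla\Phi(x)|\le|\nabla\Phi(0)|+|x|/6$, we have $\E e^\Psi<\infty$. Moreover $2|\nabla\Psi|^2\le\Psi/2$. By \eqref{eq:exp}, $\E e^\Psi\le e^{\E\Psi}(\E e^\Psi)^{1/2}$. By \eqref{eq:exp} again, $\E e^\Phi\le\E e^\Psi\le e^{2\E\Psi}$.
\end{proof}

The second is a one-dimensional form of the argument of \cite{OV}.

\begin{Lem}\label{lem:heat}
Let $Y$ be a random vector, $\psi\ne0$ a fixed vector, $g$ an independent standard normal variable, and $s_0,v>0$. Suppose that for each $s\in[0,v]$ there is a pair $(Y_s,\Xi_s)$ such that $Y_s$ has the law of $Y+\sqrt{s_0+s}\,g\psi$, $\|\Xi_s\|_*\le\kappa$, and
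\[
\E\,\partial_\psi F(Y_s)=\E[\Xi_sF(Y_s)]
\]
for all smooth compactly supported $F$. Then $Y_0$ and $Y_v$ can be coupled so that $Y_v-Y_0=\vartheta\psi$, with $\|\vartheta\|_*\le v\kappa/2$.
\end{Lem}

\begin{proof}
Write $Y_s=Y^\perp+T_s\psi$, with $Y^\perp$ orthogonal to $\psi$. The law of $Y^\perp$ does not depend on $s$. Given $Y^\perp$, the variable $T_s$ has a smooth positive density $p_s$, and $\partial_sp_s=p_s''/2$. The hypothesis says that $-(p_s'/p_s)(T_s)=\E[\Xi_s\mid Y_s]$.

Now realize all the $T_s$ as the quantiles of $p_s$ at one uniform variable, independent of $Y^\perp$. Differentiating the equation that defines the quantile gives $\partial_sT_s=-\frac12(p_s'/p_s)(T_s)$. So $\|\partial_sT_s\|_*\le\kappa/2$, and we integrate in $s$.
\end{proof}

The third is F\"ollmer's coupling \cite{Fol,Leh}.

\begin{Lem}\label{lem:reverse}
Let $L$ be positive definite. Let $dY_t=-LY_t\,dt+\sqrt{2L}\,dB_t$, with $Y_0$ bounded and independent of $B$. Denote by $p_t$ the density of $Y_t$, and put $\rho_t=Y_t+\nabla\log p_t(Y_t)$. For every $t_0>0$, the vector
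\[
Z=Y_{t_0}-\int_{t_0}^\infty2Le^{-(t-t_0)L}\rho_t\,dt
\]
is standard Gaussian.
\end{Lem}

\begin{proof}
Let $T>t_0$. The time reversal theorem \cite{HP} states that $\hat Y_s=Y_{T-s}$, $0\le s\le T-t_0$, satisfies
\[
d\hat Y_s=\big(L\hat Y_s+2L\nabla\log p_{T-s}(\hat Y_s)\big)\,ds+\sqrt{2L}\,d\hat B_s
\]
for a Brownian motion $\hat B$. The drift equals $-L\hat Y_s+2L\rho_{T-s}$. By variation of constants,
\[
Y_{t_0}-e^{-(T-t_0)L}Y_T-\int_{t_0}^T2Le^{-(t-t_0)L}\rho_t\,dt
\]
is centered Gaussian with covariance $1-e^{-2(T-t_0)L}$. Both $Y_t$ and $\rho_t$ are bounded in $L^1$ for $t\ge t_0$, so we may let $T\to\infty$.
\end{proof}

\end{document}
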